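\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\newcommand{\EXP}{\mathrm{EXP}}
\newcommand{\DTIME}{\mathrm{DTIME}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\subNS}{\mathrm{subNS}}
\newcommand{\Sim}{\mathrm{Sim}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Non-Signaling Proofs with $O(\log n/\log\log n)$ Provers are in $\PSPACE$,\\ and a Matching Barrier}
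\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Holden and Kalai showed that non-signaling proofs with $O(\sqrt{\log n})$ provers, negligible soundness and almost perfect completeness are contained in $\PSPACE$. We raise the number of provers to $O(\log n/\log\log n)$ and allow any inverse-polynomial completeness. More generally, we approximate the non-signaling value of a $k$-player game to within a factor $2\cdot k!$ in polynomial space, for every $k\le\poly(n)$.

The new bound meets a barrier. For every efficiently computable $k=\omega(\log n/\log\log n)$, we construct $k$-prover non-signaling proofs with negligible soundness for a superpolynomial time class. Extending the containment to any such $k$ would therefore separate $\mathrm P$ from $\PSPACE$.

For a constant number of provers we remove the assumption of small soundness altogether: any inverse-polynomial gap gives $\PSPACE$. This was open for three provers.
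\end{abstract}

\section{Introduction}

In a multi-prover interactive proof (MIP)~\cite{BGKW}, a verifier checks a claim by questioning several provers in isolation. If each answer depends only on the question that prompted it, such proofs capture $\mathrm{NEXP}$~\cite{BFL}. Isolation alone does not guarantee this, since entangled provers can correlate their answers in other ways. A \emph{non-signaling} strategy~\cite{PR} is subject only to the rule that the joint distribution of the answers of any set of provers is determined by the questions to that set.

\paragraph{Applications of non-signaling.}
MIPs that are sound against such strategies can be compiled into one-round delegation schemes~\cite{KRR13,KRR14}. They also give hardness results for approximating linear programs in small space~\cite{KRReg}. The number of provers is a basic cost in both applications, which leads to the question studied here:

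\medskip
\emph{How many provers does a non-signaling proof need in order to go beyond polynomial space?}
\medskip

\noindent We write NS MIP for a one-round MIP with non-signaling soundness.

\subsection{Prior Work}

Two-prover NS MIPs characterize $\PSPACE$, by results of Ito, Kobayashi and Matsumoto~\cite{IKM} and Ito~\cite{Ito}. Polynomially many provers characterize $\EXP$, by Kalai, Raz and Rothblum~\cite{KRR14}. Ito asked whether his upper bound extends to three provers. Constructions with exponentially long queries are studied in~\cite{CMS,JKS}.

To our knowledge, the best upper bound for $k>2$ is that of Holden and Kalai~\cite{HK}. They proved that completeness $1-2^{-\Omega(k^2)}$ and soundness $2^{-\Omega(k^2)}$, with suitable constants, give a language decidable in space $\poly(n,2^{k^2})$. For negligible errors this yields $\PSPACE$ when $k=O(\sqrt{\log n})$. Their proof passes through the sub-non-signaling strategies of Lancien and Winter~\cite{LW} and a theorem of Holmgren and Yang~\cite{HY}.

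They left two questions. The first is whether three provers with completeness $2/3$ and soundness $1/3$ could capture $\EXP$. The second is whether sub-non-signaling value $1-2^{-\Omega(k)}$ forces non-signaling value $2^{-O(k)}$, which would place $O(\log n)$ provers in $\PSPACE$.

\subsection{Our Results}

\begin{theorem}\label{thm:one}
For every $k\le\poly(n)$, a language with a $k$-prover NS MIP of completeness $\mathsf c$ and soundness $\mathsf s$, where $\mathsf c\ge 2\cdot k!\cdot\mathsf s$, is in $\PSPACE$. In particular, this holds for $k=O(\log n/\log\log n)$, negligible soundness and $\mathsf c\ge1/\poly(n)$.
\end{theorem}

Compared with~\cite{HK}, the required soundness improves from $2^{-\Theta(k^2)}$ to $2^{-\Theta(k\log k)}$, the completeness need not be close to $1$, and the space loses its exponential dependence on $k$.

\paragraph{Arbitrary gaps.} The next theorem answers Ito's question. It also shows that the first question of~\cite{HK} has a negative answer unless $\EXP=\PSPACE$.

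\begin{theorem}\label{thm:two}
For every constant $k$, a language with a $k$-prover NS MIP satisfying $\mathsf c-\mathsf s\ge1/\poly(n)$ is in $\PSPACE$.
\end{theorem}

\paragraph{The limit on the number of provers.}

\begin{theorem}\label{thm:three}
Let $k(n)=\omega(\log n/\log\log n)$ be computable in time $\poly(n)$. There is a function $r(n)\to\infty$, computable in time $\poly(n)$, such that every language in $\DTIME(n^{r(n)})$ has an NS MIP with at most $k$ provers, negligible soundness and perfect completeness. The honest provers are local. If all languages with such proofs are in $\PSPACE$, then $\mathrm P\ne\PSPACE$.
\end{theorem}

This is a barrier and not an unconditional separation from $\PSPACE$. It applies in particular to $k=\log n$. The route to $O(\log n)$ provers proposed in~\cite{HK} fails unconditionally, and we determine the true loss in their conversion up to a constant factor in the exponent.

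\begin{theorem}\label{thm:four}
A $k$-player game of sub-non-signaling value at least $1-\epsilon$ has non-signaling value at least $(1-k2^k\epsilon)/(2^kk!)$. For every $k\ge4$, some $k$-player game has sub-non-signaling value $1$ and non-signaling value at most $(4/k)^{\lfloor k/4\rfloor}$.
\end{theorem}

\section{Our Techniques}

\subsection{Overview of Theorem~\ref{thm:one}}

Suppose that the players are questioned one at a time, in an adaptively chosen order. A non-signaling strategy assigns total mass $1$ to the possible outcomes of every such interrogation. We relax this to ``at most $1$'', and show that any table satisfying the relaxation is dominated by $k!$ times a non-signaling strategy. The rounding uses the inclusion--exclusion formula with a dummy answer from~\cite{HK}. Applied to the values obtained by backward induction, this formula needs no normalization and works on all question tuples. Thus the step through~\cite{HY}, which cost $2^{O(k^2)}$, disappears.

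The relaxation is a packing program with doubly exponentially many constraints, so Young's algorithm~\cite{Young}, used in~\cite{Ito,HK}, does not give polynomial space. We smooth the constraints and use truncated multiplicative updates, an idea of Allen-Zhu and Orecchia~\cite{AO}.

\subsection{Overview of Theorem~\ref{thm:two}}

If every interrogation also has mass \emph{at least} $1-\Delta$, the rounding loses only an additive $O(k!\Delta)$. This gives an exact penalty formula for the non-signaling value. We evaluate it by letting a questioner and an answerer learn against each other. Multiplicative weights are a familiar route to $\PSPACE$ bounds (see~\cite{GW}), and we use the regret decomposition of~\cite{ZJBP}. The difficulty is that the probability of reaching a node changes over time. We overcome it by running each level of the tree on its own time scale.

\subsection{Overview of Theorems~\ref{thm:three} and~\ref{thm:four}}

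We first give a protocol for time $n^r$ with $2^{O(r)}$ provers and gap $2^{-O(r)}$. Its analysis searches for a step at which the provers' account of the computation becomes false, as in the refereed games of Feige and Kilian~\cite{FK97}, and then applies a form of sum-check~\cite{LFKN}. The location of that step is hidden by the subcube sharing used in private information retrieval~\cite{CGKS}.

We then amplify. When a game is played by a few provers chosen at random from $k$, the idle provers still constrain the strategy. This is the monogamy of non-signaling correlations~\cite{MAG}. Combined with a variant of miss/match repetition~\cite{FK94}, it lets each small group of provers reduce the soundness by a factor $k^{\Omega(1)}$ instead of a constant.

\section{Preliminaries}

\subsection{Non-signaling Games}

A $k$-player game $\G=(\Q,\A,V,\pi)$ has finite sets $\Q=\prod_iQ_i$ and $\A=\prod_iA_i$, a distribution $\pi$ on $\Q$, and an acceptance probability $V:\Q\times\A\to[0,1]$. Put $\omega(q,a)=\pi(q)V(q,a)$. A \emph{table} is a function $p:\Q\times\A\to\mathbb R_{\ge0}$, and its \emph{value} is $\ip{\omega,p}$. Subscripts $S\subseteq[k]$ denote restriction, and $p_q(a_S)$ is the sum of $p(q,a')$ over all $a'$ with $a'_S=a_S$.

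\begin{definition}
A table $p$ is a \emph{non-signaling strategy} if there are distributions $\Sim_{S,q_S}$ on $\A_S$ with $p_q(a_S)=\Sim_{S,q_S}(a_S)$ for all $S,q,a_S$. It is \emph{sub-non-signaling} if this holds with $\le$ in place of $=$. The maximal values are denoted $\V_\NS(\G)$ and $\V_\subNS(\G)$.
\end{definition}

Non-signaling is preserved by shared randomness, local processing, and merging players. It is also preserved by conditioning on the questions and answers of some players and then removing them.

A polynomial-time verifier defines a game $\G_x$ for each input $x$ of length $n$. It has completeness $\mathsf c$ and soundness $\mathsf s$ if $\V_\NS(\G_x)\ge\mathsf c(n)$ on inputs in the language and $\V_\NS(\G_x)\le\mathsf s(n)$ on the others. We assume that $\mathsf c$ is computable in time $\poly(n)$. Our upper bounds thus allow even the honest provers to be non-signaling.

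\subsection{Interrogations}

An \emph{interrogation} is a perfect-information game of depth $2k$. A questioner picks a player $i$ not picked before and a question $q_i$, an answerer replies with $a_i$, and this is repeated $k$ times. Each leaf $\ell$ determines a pair $(q,a)$, so tables can be viewed as functions on leaves.

We identify a randomized questioner strategy with the vector $y$, where $y(\ell)$ is the product of the probabilities of the questioner's moves on the path to $\ell$. Answerer strategies $X$ are treated likewise, so that $\ip{y,X}=1$. Define
\[
\|p\|=\max_y\ip{y,p},\qquad \low(p)=\min_y\ip{y,p}.
\]
The function $\|\cdot\|$ is convex and monotone, and $\ip{\omega,p}\le\|p\|$. A non-signaling strategy $P$ is an answerer strategy, namely the one that replies according to its conditional marginals. Hence $\ip{y,P}=1$ for every $y$. By backward induction, $\|p\|=\sigma_\emptyset$, where
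\begin{equation}\label{eq:sigma}
\sigma_{[k]}=p,\qquad \sigma_S(q_S,a_S)=\max_{i\notin S,\;q_i}\ \sum_{a_i}\sigma_{S\cup\{i\}}(q_{S\cup\{i\}},a_{S\cup\{i\}}).
\end{equation}

\subsection{Small Space and Online Learning}\label{sec:space}

Objects of exponential size are represented by procedures that compute their entries. For $\G_x$, the entries of $\omega$ are computable exactly in polynomial space.

Our algorithms consist of stages. Each stage produces an array of short integers by rounding, to a stated tolerance, expressions in the input and earlier arrays. These expressions have polynomial depth. Apart from a final subtraction, they apply sums, maxima, products, quotients, powers and exponentials to numbers of magnitude $2^{\pm\poly}$, and all summands are nonnegative. Depth-first evaluation with polynomially many bits therefore meets the tolerance in polynomial space. By recomputing entries on demand, $R$ stages of space $s$ each can be run in space $O(Rs)$.

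We use the Hedge algorithm~\cite{FS}. It plays each of $B$ actions with probability proportional to the exponential of a small multiple of its cumulative payoff. For any $T=O(\delta^{-2}\log 2B)$ payoff vectors in $[0,1]^B$, with a suitable constant in $T$, its average payoff is at least that of the best action minus $\delta$. This remains true if it sees the payoffs only to within $\delta/4$.

\section{Non-Signaling Games with $k$ Players and $O(1/k!)$ Soundness are in $\PSPACE$}

We use two theorems. The first is a rounding statement.

\begin{theorem}\label{thm:round}
For every table $p$ there is a non-signaling strategy $P$ with $p\le k!\,\|p\|\,P$ entrywise.
\end{theorem}

The second is an algorithm. A \emph{max-sum circuit} has nonnegative variables and gates computing maxima and sums, and each variable has a path to the output. The vector $u$ below is a dual certificate, whose full strength is needed in Section~\ref{sec:const}.

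\begin{theorem}\label{thm:pack}
Let $F$ be a max-sum circuit in variables $(z_j)_{j\in J}$, with at most $2^L$ nodes and depth at most $L$. Let $c_j\in\{0\}\cup[2^{-L},1]$, $X_j\in[2^{-L},1]$ and $0<\epsilon\le1$. In space $\poly(L,1/\epsilon)$ one can compute $u\in[0,1]^J$ and $z$ with $0\le z\le X$ and $F(z)\le1$, such that every $z'\ge0$ with $F(z')\le1$ satisfies
\begin{equation}\label{eq:dual}
\sum_jc_j\big((1-u_j)z'_j+u_jX_j\big)\le(1+\epsilon)\ip{c,z}.
\end{equation}
\end{theorem}

\paragraph{Proof of Theorem~\ref{thm:one}.}
By~\eqref{eq:sigma}, $\|\cdot\|$ is a max-sum circuit with $L=\poly(n)$. Apply Theorem~\ref{thm:pack} to it with $c=\omega$, $X\equiv1$ and $\epsilon=1/2$. Taking $z'\le 1$ to be an optimal non-signaling strategy gives $\V_\NS\le\frac32\ip{\omega,z}$. Theorem~\ref{thm:round} gives $\ip{\omega,z}\le k!\,\V_\NS$. Thus $\ip{\omega,z}$ is at least $2\mathsf c/3$ on inputs in the language and at most $\mathsf c/2$ on the others. For the last assertion, $k=O(\log n/\log\log n)$ implies $k!\le\poly(n)$, so $\mathsf c\ge2\cdot k!\cdot\mathsf s$ for all large $n$.\qed

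\subsection{The Proof of Theorem~\ref{thm:round}}

Give each player a new answer $*$. We write $(a_S,*)$ for the tuple that equals $a_S\in\A_S$ on $S$ and $*$ elsewhere. For $\tau_T:\Q_T\times\A_T\to\mathbb R$ and $S\subseteq T$, let $\tau_T(q_T,a_S)$ denote the sum over the answers in $T\setminus S$.

\begin{lemma}\label{lem:ie}
For any functions $(\tau_S)_{S\subseteq[k]}$ with $\tau_\emptyset=1$, the signed measures
\[
P_q(a_S,*)=\sum_{T\supseteq S}(-1)^{|T\setminus S|}\,\tau_T(q_T,a_S)
\]
have total mass $1$ and equal $\tau_{[k]}$ on $\A$. Their marginal on any set $U$ depends only on $q_U$.
\end{lemma}

\begin{proof}
Writing $[b]$ for the point mass at $b$,
\[
P_q=\sum_T\sum_{a_T}\tau_T(q_T,a_T)\bigotimes_{i\in T}\big([a_i]-[*]\big)\otimes\bigotimes_{i\notin T}[*].
\]
Summing out player $i$ annihilates every term with $i\in T$. So only terms with $T\subseteq U$ contribute to the marginal on $U$, and only $T=\emptyset$ contributes to the total mass.
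\end{proof}

\paragraph{Proof of Theorem~\ref{thm:round}.}
We may assume $\|p\|=1$. Apply Lemma~\ref{lem:ie} to $\tau_S=\frac{(k-|S|)!}{k!}\sigma_S$. Then $P=p/k!$ on $\A$, and~\eqref{eq:sigma} gives
\begin{equation}\label{eq:exclusive}
\sum_{i\notin T}\tau_{T\cup\{i\}}(q_{T\cup\{i\}},a_T)\le\tau_T(q_T,a_T).
\end{equation}
Fix $q,S,a_S$, and let $m_j$ be the sum of $\tau_T(q_T,a_S)$ over $T\supseteq S$ with $|T\setminus S|=j$. Summing~\eqref{eq:exclusive} over these $T$ and over the extensions $a_T$ of $a_S$ yields $(j+1)m_{j+1}\le m_j$. Hence $P_q(a_S,*)=m_0-m_1+m_2-\cdots\ge0$, and $P$ is a non-signaling strategy. Finally, each player replaces $*$ by a fixed legal answer, which can only increase the entries on $\A$.\qed

\subsection{The Proof of Theorem~\ref{thm:pack}}

For coordinates with $c_j=0$, set $z_j=u_j=0$ and delete the variable, along with gates left without inputs. Since $F$ is monotone, we may assume $c>0$. Let $\delta=\epsilon/10$.

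\paragraph{Step 1: Smoothing.}
Consider the circuit $\max\{F(z),\max_jz^\circ_j/X_j\}$ in two sets of variables. Replace each maximum by an $\ell_\rho$ norm, and call the result $f(z,z^\circ)$. For a suitable $\rho=O(L^2/\delta)$, it lies between the original circuit and $1+\delta$ times that circuit.

Let $h(z)=f(z,z)$, and let $a,b>0$ be the gradients of $f$ in its two arguments at a positive point $(z,z)$. The function $f$ is convex and homogeneous of degree one. Therefore $\ip{a+b,z}=h(z)$, and
\begin{equation}\label{eq:grad}
\ip{a,z'}+\ip{b,X}\le f(z',X)\le1+\delta\qquad\text{whenever }F(z')\le1.
\end{equation}

For $\xi\in[-1,1]^J$, put $\phi(s)=\ln h\big((z_je^{s\xi_j})_j\big)$. We claim that $\phi''\le(L+1)\rho$. Define the same function at every node. At the inputs it is linear with slope in $[-1,1]$. At an $\ell_\nu$ gate, $\nu\in\{1,\rho\}$, with children $\phi_i$,
\[
\phi'=\E_i\,\phi_i',\qquad \phi''=\E_i\,\phi''_i+\nu\operatorname{Var}_i(\phi'_i),
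\]
where $i$ has probability proportional to $e^{\nu\phi_i}$. The claim follows by induction on depth.

\paragraph{Step 2: The iteration.}
Let $\eta=\delta/((L+1)\rho)$, and start from the all-ones vector $z^0$. At the current point $z$ put
\[
v=\frac{\ip{c,z}}{h(z)},\qquad g_j=\frac{v\,(a_j+b_j)}{c_j},\qquad \xi_j=1-\min\{g_j,2\}.
\]
Round $\xi_j$ to a short rational $\tilde\xi_j\in[-1,1]$ within distance $\delta$, and multiply $z_j$ by $e^{\eta\tilde\xi_j}$.

The numbers $\mu_j=c_jz_j/\ip{c,z}$ sum to $1$, and so do the numbers $\mu_jg_j=z_j(a_j+b_j)/h(z)$. Also $g_j\xi_j\le1-g_j$: for $g_j\le2$ this says $(1-g_j)^2\ge0$, and otherwise it is immediate. In the direction $\tilde\xi$ we therefore have
\[
\phi'(0)=\sum_j\mu_jg_j\tilde\xi_j\le\delta+\sum_j\mu_j(1-g_j)=\delta.
\]
So each step increases $\ln h$ by at most $2\eta\delta$. Since $z_j\le h(z)$ and $\ln h(z^0)=O(L^2)$, after $T$ steps
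\[
\eta\sum_{t<T}\tilde\xi_j^t=\ln z_j^T\le O(L^2)+2\eta\delta T.
\]
For a suitable $T=O(L^2/(\eta\delta))$ this gives $\avg_t\tilde\xi^t_j\le3\delta$, and hence $\avg_tg^t_j\ge1-4\delta$, for every $j$.

\paragraph{Step 3: The output.}
Let $\bar a,\bar b$ be the averages of the gradients, and let $v^*=\max_tv^t$. We have shown that $(1-4\delta)c\le v^*(\bar a+\bar b)$. Output $u_j=\bar b_j/(\bar a_j+\bar b_j)$, and output $z=z^t/h(z^t)$ for an index $t$ with $v^t\ge v^*/(1+\delta/4)$. Then $z\le X$, $F(z)\le1$ and $\ip{c,z}=v^t$. By~\eqref{eq:grad}, the left side of~\eqref{eq:dual} is at most
\[
\frac{v^*}{1-4\delta}\big(\ip{\bar a,z'}+\ip{\bar b,X}\big)\le\frac{(1+\delta)(1+\delta/4)}{1-4\delta}\ip{c,z}\le(1+\epsilon)\ip{c,z}.
\]
A partial derivative of $f$ is a sum, over paths in the circuit, of products of local derivatives. Each of the $T=\poly(L,1/\epsilon)$ steps is thus a stage in the sense of Section~\ref{sec:space}.\qed

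\section{Non-Signaling Games with $O(1)$ Players and Any Gap are in $\PSPACE$}\label{sec:const}

Theorem~\ref{thm:two} follows from the next statement, with $\epsilon$ an inverse polynomial below a quarter of the gap.

\begin{theorem}\label{thm:additive}
$\V_\NS(\G_x)$ can be approximated to within $\pm\epsilon$ in space $(k!\cdot n/\epsilon)^{O(k)}$.
\end{theorem}

\subsection{An Exact Penalty}

\begin{lemma}\label{lem:penalty}
If $\|p\|\le1$, then $\ip{\omega,p}\le\V_\NS+7k!\,(1-\low(p))$.
\end{lemma}

\begin{proof}
Let $\Delta=1-\low(p)$. Apply Lemma~\ref{lem:ie} with $\tau_\emptyset=1$ and $\tau_S=\sigma_S$ for $S\neq\emptyset$, obtaining signed measures $P_q$. By~\eqref{eq:sigma}, $p_q(a_S)\le\tau_T(q_T,a_S)\le\tau_S(q_S,a_S)$ whenever $S\subseteq T$. For $S\ne[k]$ define
\[
e_S(q_S,a_S)=\tau_S(q_S,a_S)-\min_{q':\,q'_S=q_S}p_{q'}(a_S)\ge0.
\]
The signs in the formula for $P_q(a_S,*)$ sum to zero, so $P_q(a_S,*)\ge-2^{k-|S|}e_S(q_S,a_S)$.

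View $e_S$ as a table for the players in $S$. We claim that $\|e_S\|\le\Delta$. Any questioner strategy $y$ for these players has $\ip{y,\tau_S}\le1$ by~\eqref{eq:sigma}. Extend it to a strategy $y'$ for all players by asking the minimizing $q'$. Then $\ip{y,e_S}=\ip{y,\tau_S}-\ip{y',p}\le\Delta$, as claimed.

By Theorem~\ref{thm:round}, $e_S\le|S|!\,\Delta R^S$ for a non-signaling strategy $R^S$ of the players in $S$. (For $S=\emptyset$ take $R^S=1$.) Extend $R^S$ by having the other players answer $*$. Then
\[
P+\Delta\sum_{S\ne[k]}2^{k-|S|}|S|!\,R^S
\]
is nonnegative, has non-signaling marginals, and equals $p$ on $\A$. Its total mass is at most $1+\Delta k!\sum_{j\ge1}2^j/j!\le1+7k!\Delta$. Normalizing and replacing the stars gives $\ip{\omega,p}\le(1+7k!\Delta)\V_\NS$.
\end{proof}

\subsection{Learning on Nested Time Scales}

Products of functions on leaves are taken entrywise.

\begin{lemma}\label{lem:learn}
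For $\delta>0$ there is a procedure with $\poly(n,1/\delta)^{2k}$ rounds and the following guarantee. In round $t$ it outputs strategies $y^t,X^t$, with entries at least $2^{-\poly(n,1/\delta)}$. It then receives arbitrary payoffs $\alpha^t,\beta^t$, which are functions from leaves to $[0,1]$. For all strategies $y,X$,
\[
\avg_t\ip{y^t,\alpha^tX^t}\ge\avg_t\ip{y,\alpha^tX^t}-\delta,\qquad
\avg_t\ip{y^t,\beta^tX^t}\ge\avg_t\ip{y^t,\beta^tX}-\delta.
\]
Each round is a stage of space $\poly(n,1/\delta)$.
\end{lemma}

\begin{proof}
Let $D=2k$, and let $T=\poly(n,1/\delta)$ be the number of steps Hedge needs for regret $\delta/D$ at any node. Run $T^D$ rounds. For $0\le d<D$, divide the rounds into consecutive \emph{$d$-epochs} of length $T^{D-d}$, each consisting of $T$ equal blocks.

Every node $h$ of depth $d$ runs its own copy of Hedge. The copy restarts with each $d$-epoch and takes one step per block. Let $U_t(h,m)$ be the expected payoff of the owner of $h$ ($\alpha^t$ for the questioner, $\beta^t$ for the answerer) when move $m$ is made at $h$ and both parties then follow $y^t,X^t$. The payoff given to Hedge for $m$ is the average of $U_t(h,m)$ over the block. The lower bound on the entries follows from the form of Hedge.

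Fix one party and an alternative strategy for it. Switch to the alternative one depth at a time, starting from the root. The switch at depth $d$ changes that party's payoff in round $t$ by
\[
\sum_{h\text{ of depth }d}\kappa_t(h)\Big(\E_{m\sim\text{alternative}}U_t(h,m)-\E_{m\sim\text{current}}U_t(h,m)\Big).
\]
Here $\kappa_t(h)$ is the probability of reaching $h$ under the alternative strategy and the opponent's current strategy. It depends only on moves at depths below $d$, so it is constant throughout each $d$-epoch. The bracket averages to at most $\delta/D$ over an epoch, and $\sum_h\kappa_t(h)=1$. Summing over the depths proves both inequalities.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:additive}}

Let $\lambda=1/(7k!)$ and $\delta=\lambda\epsilon/4$. Let $J$ be the disjoint union of the set of leaves and $\Q\times\A$. For $z\in\mathbb R_{\ge0}^J$, let $p_z(q,a)$ be the maximum of the $k!+1$ coordinates of $z$ that correspond to $(q,a)$. Then $F(z)=\|p_z\|$ is a max-sum circuit.

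Run the procedure of Lemma~\ref{lem:learn}. In round $t$, apply Theorem~\ref{thm:pack} to $F$ with accuracy $\delta$. On the leaves, use weights $y^t$ and upper bounds $X^t$. On $\Q\times\A$, use weights $\lambda\omega$ and upper bounds $1$. This returns $z^t$ and $u^t$, with objective value
\[
W_t=\ip{y^t,z^t}+\lambda\ip{\omega,z^t}\le2,
\]
where each inner product is over the appropriate part of $J$. On the leaves, set $\alpha^t=1-z^t/X^t$ and $\beta^t=u^t$. Let $W=\avg_tW_t$. We output $(W-1)/\lambda$.

For a lower bound on $W$, let $P$ be an optimal non-signaling strategy, and let $z'$ equal $P$ on both parts of $J$. Then $F(z')=1$ and $z'\le1$, so~\eqref{eq:dual} gives
\[
\ip{y^t,(1-u^t)P}+\ip{y^t,u^tX^t}+\lambda\V_\NS\le W_t+2\delta.
\]
Average over $t$ and use the answerer's guarantee with $X=P$. Since $\ip{y^t,P}=1$, we obtain $W\ge1+\lambda\V_\NS-3\delta$.

For an upper bound, let $\bar p=\avg_tp_{z^t}$, so that $\|\bar p\|\le1$. Since $\ip{y,\alpha^tX^t}=1-\ip{y,z^t}$, the questioner's guarantee gives $\avg_t\ip{y^t,z^t}\le\low(\bar p)+\delta$. By Lemma~\ref{lem:penalty},
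\[
W\le\low(\bar p)+\lambda\ip{\omega,\bar p}+\delta\le1+\lambda\V_\NS+\delta.
\]
The output is thus within $3\epsilon/4$ of $\V_\NS$, leaving room for its numerical evaluation. There are $\poly(n,k!/\epsilon)^{2k}$ rounds, each using space $\poly(n,k!/\epsilon)$.\qed

\section{Non-Signaling Proofs with $\omega(\log n/\log\log n)$ Provers for Superpolynomial Time}

\subsection{Playing with Randomly Chosen Provers}

Let $\HH$ be a game with $b$ players, and let $s\ge b$. An \emph{$s$-player symmetric strategy} for $\HH$ is a non-signaling strategy for $s$ players that is invariant under permuting them. Each of these players may receive a null question, or any question of any player of $\HH$, tagged with that player's index. Let $\V^{(s)}(\HH)$ be the largest probability with which the first $b$ players of such a strategy win $\HH$.

The $k$-player game $\HH^{k,g}$ plays $g$ independent instances of $\HH$ with $gb$ distinct, uniformly chosen players. Each is told its instance, its index and its question. The other players receive null questions. The verifier accepts if all instances are won. A perfect local strategy for $\HH$ gives one for $\HH^{k,g}$.

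\begin{lemma}\label{lem:place}
If $(g-1)b+s\le k$, then $\V_\NS(\HH^{k,g})\le\V^{(s)}(\HH)^g$.
\end{lemma}

\begin{proof}
Averaging a strategy over all permutations of the players preserves its value and makes it symmetric. We may then fix the assignment of players to instances. Condition on the questions and answers in the first $i-1$ instances. At least $s$ players remain. On questions labeled with instance $i$, they form a symmetric strategy for $\HH$. The questions of instance $i$ are independent of the conditioning, so it is won with conditional probability at most $\V^{(s)}(\HH)$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:four}.}
Let $p$ be sub-non-signaling with value at least $1-\epsilon$. Let $d(q)=1-\sum_ap(q,a)$, so that $\E_\pi d\le\epsilon$. For $T=S\cup\{i\}$ with $i\notin S$, call $a_S$ \emph{heavy} for $(T,q_T)$ if $\Sim_{T,q_T}(a_S)>2\,\Sim_{S,q_S}(a_S)$. In that case $p_q(a_S)\le\Sim_{T,q_T}(a_S)-p_q(a_S)$. These differences are nonnegative for all $a_S$ and sum to $d(q)$.

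Obtain $p'$ from $p$ by zeroing every entry $(q,a)$ that is heavy for one of the $k2^{k-1}$ pairs $(S,i)$. Its value is at least $1-k2^k\epsilon$. Downward induction in~\eqref{eq:sigma} for $p'$ gives $\sigma_S(q_S,a_S)\le2^{k-|S|}\Sim_{S,q_S}(a_S)$, because the sum belonging to a heavy choice of $(i,q_i)$ vanishes. So $\|p'\|\le2^k$, and Theorem~\ref{thm:round} proves the first assertion.

For the second, take a prime $\rho\ge k^2$. In the game $\HH$, Alice and Bob receive uniform $x,y\in\F_\rho$ and must answer $a,b$ with $a-b=xy$. Choosing $a$ uniformly and putting $b=a-xy$ is a perfect non-signaling strategy. Let $g=\lfloor k/4\rfloor$. In $\HH^{k,g}$, use independent copies of this strategy on every question tuple in which no pair (instance, index) is repeated, and assign mass zero to all other tuples. This is sub-non-signaling and has value $1$.

Now use a symmetric strategy of value $v$ to play one Alice against $m=\lceil k/2\rceil$ Bobs with independent questions. If two Bobs both win, then $b'-b=x(y-y')$. Their answers are independent of $x$, so this has probability at most $2/\rho$. Inclusion--exclusion gives $mv\le1+\binom m2\frac2\rho\le2$. Thus $\V^{(m+1)}(\HH)\le4/k$, and Lemma~\ref{lem:place} applies.\qed

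\subsection{Amplifying Soundness}

Let $\G$ be a $t$-player game with $V\in\{0,1\}$, and let $m\ge1$ and $N=m^{t+1}$. Define a game $\HH$ with players $0,\dots,t$ as follows.

Choose a random set $I\subseteq[N+m]$ of size $N$. For each position $i\in I$, draw $q^i\sim\pi$. For each $i\notin I$, draw the entries $q^i_j$ independently from the marginals $\pi_j$. Player $0$ receives $I$ and $(q^i)_{i\in I}$, and returns a full answer tuple for each $i\in I$. Player $j\ge1$ receives the list $(q^i_j)_{i\in[N+m]}$ and answers every position. We say that it \emph{matches} if it agrees with the $j$th entries of player $0$'s answers on $I$. The verifier accepts if player $0$'s answers win all $N$ instances and every other player matches. A perfect deterministic local strategy for $\G$ gives one for $\HH$.

\begin{lemma}\label{lem:amp}
If $\V_\NS(\G)\le1-\gamma$, then $\V^{(3tm)}(\HH)\le 3t/(\gamma\sqrt m)$.
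\end{lemma}

\begin{proof}
Fix a symmetric strategy of value $v$. Sample $I$ and $(q^i)_{i\in I}$, a random ordering $i_1,\dots,i_m$ of the other positions, and a uniform $h\in\{0,\dots,m-1\}$. For each $j$, sample entries from $\pi_j$ for the positions $i_1,\dots,i_h$. Finally, sample a \emph{live} tuple $q\sim\pi$.

A \emph{scout} for $j$ is a player whose list has the sampled entries on $I\cup\{i_1,\dots,i_h\}$ and fresh independent entries elsewhere. A \emph{worker} for $j$ is defined in the same way, except that its entry at $i_{h+1}$ is $q_j$. Query player $0$, together with one scout and $m$ workers for each $j$. This uses at most $3tm$ players. Let $E$ be the event that player $0$ and the scouts win $\HH$. Then $\Pr[E]=v$, which we may assume positive.

Conditioning on $E$ gives a strategy for $\G$. The players share all the sampled data other than $q$, and the questions and answers of player $0$ and the scouts. These are independent of $q$. Player $j$ runs its $m$ workers and outputs the answer at $i_{h+1}$ of the first one that matches, or a default answer if none does. This strategy is non-signaling, so it loses with probability at least $\gamma$. If $E$ holds and it loses, one of the following occurs.
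\begin{enumerate}
\item For some choice of one worker per $j$, their answers win at every position of $I$ and lose at $i_{h+1}$.
\item For some $j$, the scout matches and no worker does.
\end{enumerate}

For the first event, fix a choice of workers. Their lists contain independent samples of $\pi$ on $I\cup\{i_{h+1}\}$, and samples of $\prod_j\pi_j$ elsewhere. Given the lists and this set, $i_{h+1}$ is uniform in the set. By non-signaling, this stays true given their answers. So $i_{h+1}$ is the only losing position of the set with probability at most $1/(N+1)$. The first event therefore has probability at most $m^t/(N+1)\le1/m$.

For the second event, fix $j$ and query player $0$, $m$ scouts and $m$ workers for $j$. Let $\theta$ and $\theta'$ be the fractions of scouts and of workers that match. By symmetry and non-signaling, the probability we want is $\E[\theta\cdot\mathbf 1_{\theta'=0}]\le\E|\theta-\theta'|$.

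For $0\le h\le m$, let $C_h$ be the probability that two players both match when their lists share the entries on $I\cup\{i_1,\dots,i_h\}$ and are otherwise independent. Given $h$, two scouts both match with probability $C_h$, and so do a scout and a worker. Two workers both match with probability $C_{h+1}$. Hence
\[
\E(\theta-\theta')^2\le\E_h\big[C_{h+1}-C_h\big]+\frac2m\le\frac3m.
\]
Altogether, $\gamma v\le1/m+t\sqrt{3/m}\le3t/\sqrt m$.
\end{proof}

\subsection{A Protocol with $2^{O(r)}$ Provers for Time $n^r$}

\begin{theorem}\label{thm:base}
Let $r=r(n)\ge3$ be computable in time $\poly(n)$. Every language in $\DTIME(n^{\lfloor r/3\rfloor})$ has, for all large $n$, an NS MIP with at most $9r4^r$ provers, verifier time $\poly(n,2^r)$ and soundness $1-8^{-r}/2$. It has perfect completeness with deterministic local provers, and its predicate takes values in $\{0,1\}$.
\end{theorem}

\paragraph{Encoding the computation.}
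Let $T=n^r$ and $n_1=\dots=n_r=n$. Choose distinct primes $n_{r+1},\dots,n_{2r}\in[n,2^rn]$, with product $W$. Take a one-tape machine for the language that erases its tape and head on acceptance, and retains a non-blank symbol on rejection. The standard simulation by a two-neighbor cellular automaton gives configurations $C_\tau:\mathbb Z_W\to\Gamma$, over a fixed alphabet $\Gamma$, with
\[
C_{\tau+1}(i)=\varphi\big(C_\tau(i),C_\tau(i+1)\big).
\]
(Each machine step is split into two, and the configuration drifts along the ring.) The configuration $C_0$ is blank outside $O(n)$ cells determined by the input. The input is accepted exactly when $C_T$ is all blank.

Let $\F$ be a field of characteristic two with $14rT\le|\F|\le\poly(T)$. Identify symbols with unit vectors in $\F^\Gamma$, and extend $\varphi$ bilinearly. A pair $\iota=(\tau,i)$ with $0\le\tau<T$ has $2r$ coordinates $\iota_j$. These are the base-$n$ digits $\tau_1,\dots,\tau_r$, most significant first, followed by the residues of $i$ modulo the primes. Write $C(\iota)=C_\tau(i)$.

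A \emph{point} is a tuple $w=(w_1,\dots,w_{2r})$ with $w_j\in\F^{n_j}$. Its first $r$ blocks are \emph{time blocks}, and the rest are \emph{space blocks}. Put
\[
w(\tau)=\prod_{j\le r}w_j[\tau_j],\qquad s_\tau(w)=\sum_{i\in\mathbb Z_W}C_\tau(i)\prod_{j>r}w_j[i\bmod n_j].
\]
Define $s_{\rm blank}$ in the same way from the blank configuration. The verifier can evaluate $s_{\rm blank}$, which factors as a product, and $s_0$, which differs from it in $O(n)$ terms. For matrices $Z_j\in\F^{n_j\times n_j}$, let
\[
Y[Z_1,\dots,Z_{2r}]=\sum_{\iota,\iota'}\varphi\big(C(\iota),C(\iota')\big)\prod_jZ_j[\iota_j,\iota'_j].
\]
Let $D_j(v)$ be the matrix with $v[e]$ in position $(e,e)$ if $j\le r$, or in position $(e,e+1\bmod n_j)$ if $j>r$, and with zeros elsewhere. By the Chinese remainder theorem and bilinearity,
\begin{align}
Y[D_1(w_1),\dots,D_{2r}(w_{2r})]&=\textstyle\sum_\tau w(\tau)s_{\tau+1}(w),\label{eq:Y1}\\
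Y[w'_1\otimes w''_1,\dots,w'_{2r}\otimes w''_{2r}]&=\varphi\big(\textstyle\sum_\tau w'(\tau)s_\tau(w'),\ \sum_\tau w''(\tau)s_\tau(w'')\big).\label{eq:Y2}
\end{align}

\paragraph{The protocol.}
The verifier picks independent uniform points $w^\alpha$, $\alpha\in\mathbb Z_3$. Abbreviate $K^\alpha_j=w_j^{\alpha+1}\otimes w_j^{\alpha+2}$. There are $9r$ \emph{roles}.
\begin{itemize}
\item The \emph{search role} $(\alpha,\ell)$, $0\le\ell<r$, sees $w^\alpha_1,\dots,w^\alpha_\ell$ and the space blocks of $w^\alpha$. Its honest answer is the list, for $0\le e\le n$, of
\[
S^\alpha_\ell[e]=\sum_{0\le e_1,\dots,e_\ell<n}\Big(\prod_{j\le\ell}w^\alpha_j[e_j]\Big)\,s_{e_1n^{r-1}+\dots+e_\ell n^{r-\ell}+en^{r-\ell-1}}(w^\alpha).
\]
\item The \emph{chain role} $(\alpha,j)$, $1\le j\le2r$, sees $w_i^{\alpha+1},w_i^{\alpha+2}$ for $i<j$ and $w^\alpha_i$ for $i>j$. Its honest answer is the linear map
\[
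M^\alpha_j(Z)=Y\big[K^\alpha_1,\dots,K^\alpha_{j-1},Z,D_{j+1}(w^\alpha_{j+1}),\dots,D_{2r}(w^\alpha_{2r})\big],
\]
given by its $n_j^2$ coefficients in $\F^\Gamma$.
\end{itemize}
From the answers, the verifier forms $L^\alpha_\ell=\sum_{e<n}w^\alpha_{\ell+1}[e]S^\alpha_\ell[e]$ and $R^\alpha_\ell=\sum_{e<n}w^\alpha_{\ell+1}[e]S^\alpha_\ell[e+1]$. It checks, for every $\alpha$, that
\begin{align}
&S^\alpha_0[0]=s_0(w^\alpha),\qquad S^\alpha_0[n]=s_{\rm blank}(w^\alpha),\label{c1}\\
&S^\alpha_{\ell+1}[0]=L^\alpha_\ell,\qquad S^\alpha_{\ell+1}[n]=R^\alpha_\ell&&(\ell<r-1),\label{c2}\\
&R^\alpha_{r-1}=M^\alpha_1(D_1(w^\alpha_1)),\qquad M^\alpha_j(K^\alpha_j)=M^\alpha_{j+1}(D_{j+1}(w^\alpha_{j+1}))&&(j<2r),\label{c3}\\
&M^\alpha_{2r}(K^\alpha_{2r})=\varphi\big(L^{\alpha+1}_{r-1},L^{\alpha+2}_{r-1}\big).\label{c4}
\end{align}
By~\eqref{eq:Y1} and~\eqref{eq:Y2}, honest answers satisfy~\eqref{c2}--\eqref{c4} at all points and on all inputs. They satisfy~\eqref{c1} on accepted inputs.

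There are $3r$ time blocks in total. A role that sees a set $B$ of them, where $|B|\le2r$, is served by $2^{|B|}$ provers indexed by $\{0,1\}^B$. The verifier picks a uniform \emph{corner} $b\in\{0,1\}^{3r}$ and sends each role's question to its prover $b|_B$. All other provers receive null questions. This establishes everything in Theorem~\ref{thm:base} except soundness.

\paragraph{Soundness.}
Fix a rejected input, and a non-signaling strategy that is rejected with probability $\epsilon$. We analyze it in three steps.

\paragraph{Step 1: Decoding at a fixed time.}
For $0\le\tau<T$, define an experiment $\Pr_\tau$ in which \emph{all} provers are questioned. Choose the space blocks uniformly. For each time block $(\alpha,j)$, independently split the unit vector with index $\tau_j$ into two uniformly random additive shares, numbered $0$ and $1$. Each prover receives the shares named by its index, and the space blocks of its role. The provers of any one corner $b$ then receive questions distributed exactly as in the protocol given $b$.

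The \emph{decoded answer} of a role is the sum of the answers of its provers. Let $\hat w^\alpha$ be the point with these unit vectors as time blocks and the chosen space blocks. Call a quantity computed from decoded answers at the points $\hat w^\alpha$ \emph{correct} if it equals the corresponding quantity for honest answers at these points.

If the checks pass at every corner, then the decoded answers pass the checks at the points $\hat w^\alpha$. Indeed, in each check both sides involve the same set $B$ of time blocks. On each side, every block in $B$ either is seen by exactly one of the roles appearing there, or appears explicitly and linearly, but not both. The side is also linear in each of those roles' answers. Summing the check over $\{0,1\}^B$ therefore replaces answers by decoded answers and shares by their sums.

\paragraph{Step 2: Searching for the time.}
At level $\ell$, call $e\in\{0,\dots,n\}$ \emph{bad} if the decoded $S^\alpha_\ell[e]$ is incorrect for some $\alpha$. The \emph{selected digit} is the least $e<n$ for which $e+1$ is bad, or $0$ if there is none. Let $E_\tau$ be the event that the selected digit is $\tau_{\ell+1}$ at every level $0\le\ell<r$.

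\begin{claim}\label{claim:adaptive}
If an event $\mathcal D$ depends only on the questions and answers at one fixed corner, then $\sum_\tau\Pr_\tau[E_\tau\wedge\mathcal D]=\Pr_0[\mathcal D]$.
\end{claim}

\begin{proof}
Let $E^\ell$ be the event that levels $0,\dots,\ell-1$ select $\tau_1,\dots,\tau_\ell$. Together, the search provers at those levels and the provers of the fixed corner see just one share of each time block with index $j\ge\ell$. By non-signaling, the joint distribution of their questions and answers depends only on $\tau_1,\dots,\tau_{\ell-1}$. The same is true of the rule for selecting digits at those levels. Exactly one digit is selected at level $\ell-1$, so summing $\Pr_\tau[E^\ell\wedge\mathcal D]$ over $\tau_\ell$ gives $\Pr_\tau[E^{\ell-1}\wedge\mathcal D]$. Apply this for $\ell=r,\dots,1$.
\end{proof}

In particular, $\sum_\tau\Pr_\tau[E_\tau]=1$.

\paragraph{Step 3: The contradiction.}
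Consider three exceptional events.
\begin{enumerate}
\item[(a)] Some corner fails a check.
\item[(b)] $s_T(\hat w^0)=s_{\rm blank}(\hat w^0)$.
\item[(c)] For some $\alpha$ and $j>r$, the decoded map $M^\alpha_j$ is incorrect but $M^\alpha_j(K^\alpha_j)$ is correct.
\end{enumerate}
We show that $E_\tau$ implies one of them. Suppose that $E_\tau$ holds and none occurs. By~\eqref{c1}, at level $0$ the index $0$ is not bad and $n$ is bad. So $\tau_1$ is not bad and $\tau_1+1$ is bad. By~\eqref{c2}, this situation repeats at each level. Hence all three values $L^\alpha_{r-1}$ are correct, while $R^\alpha_{r-1}$ is incorrect for some $\alpha$.

For this $\alpha$, \eqref{c3} shows that $M^\alpha_1(D_1(\hat w^\alpha_1))$ is incorrect. Whenever $M^\alpha_j(D_j(\hat w^\alpha_j))$ is incorrect, so is $M^\alpha_j(K^\alpha_j)$. For $j\le r$ this is because $D_j(\hat w_j^\alpha)=K^\alpha_j$, all three blocks being the same unit vector. For $j>r$ it is because (c) does not occur. Following~\eqref{c3}, we conclude that $M^\alpha_{2r}(K^\alpha_{2r})$ is incorrect. This contradicts~\eqref{c4}, whose right side is correct.

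It remains to bound the contribution of each event to $\sum_\tau\Pr_\tau[E_\tau]$. By Claim~\ref{claim:adaptive} and a union bound over corners, (a) contributes at most $8^r\epsilon$. The difference $s_T-s_{\rm blank}$ is a nonzero polynomial of degree $r$, so by the same claim (b) contributes at most $r/|\F|$.

For (c), fix $\tau$, $\alpha$ and $j>r$. No prover of the chain role $(\alpha,j)$ sees $w_j^{\alpha+1}$ or $w_j^{\alpha+2}$, and the honest map does not depend on them. By non-signaling, the difference between the decoded and honest maps is independent of these two blocks. If it is nonzero, it vanishes at their tensor product with probability at most $2/|\F|$. So (c) contributes at most $6rT/|\F|$. Therefore
\[
1\le8^r\epsilon+\frac{7rT}{|\F|}\le 8^r\epsilon+\frac12,
\]
which proves Theorem~\ref{thm:base}.\qed

\subsection{Proof of Theorem~\ref{thm:three}}

We may assume $k\le\log n$, and we consider only large $n$. Let $\kappa=k\log\log n/\log n$, so that $\kappa\to\infty$ and $\kappa\le\log\log n$. Choose an efficiently computable $r_0=\Theta(\log\kappa)$, with a small enough constant that $t=9r_04^{r_0}$ and $1/\gamma=2\cdot8^{r_0}$ are both at most $\sqrt\kappa$. Put $r=\lfloor r_0/3\rfloor$.

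For a language in $\DTIME(n^r)$, take the game of Theorem~\ref{thm:base} with parameter $r_0$, padded to $t$ players. Form the game $\HH$ of Lemma~\ref{lem:amp} with $m=\lfloor k/(6t)\rfloor$. Our protocol is $\HH^{k,g}$ with $g=\lfloor k/(2t+2)\rfloor$.

The verifier runs in polynomial time, since $N=m^{t+1}=n^{o(1)}$. Completeness is perfect, with local provers. As $3tm\le k/2$ and $(g-1)(t+1)\le k/2$, Lemmas~\ref{lem:place} and~\ref{lem:amp} bound the soundness by
\[
\Big(\frac{3t}{\gamma\sqrt m}\Big)^g\le k^{-g/3}=2^{-\Omega(k\log\log n/\sqrt\kappa)}=n^{-\Omega(\sqrt\kappa)},
\]
which is negligible. The random subsets and assignments can be sampled with fair coins to within statistical distance $2^{-n}$, without leaving their supports. This preserves perfect completeness and negligible soundness.

Finally, the time hierarchy theorem gives $\mathrm P\subsetneq\DTIME(n^{r(n)})$. If the latter class is contained in $\PSPACE$, then $\mathrm P\ne\PSPACE$.\qed

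\end{document}
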